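\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\N{\mathrm{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}
\def\fB{\mathfrak{B}}
\def\eps{\varepsilon}
\def\tr{\mathop{\rm tr}}
\def\sums{\sideset{}{^*}\sum}
\numberwithin{equation}{section}
\newtheorem{lem}{LEMMA}[section]
\newtheorem{prop}[lem]{PROPOSITION}
\newtheorem{theorem}{THEOREM}

\begin{document}
\title{\bf Beyond Ingham's density bound for Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We save a power in the zero-density estimate of Ingham's type for the Hecke $L$-functions of $\mathbb Q(i)$. The saving holds at every abscissa $\frac12<\sigma\le\frac34$, uniformly in the modulus, the infinity type and the height. The proof, which also works over $\mathbb Q$, combines a sieve by a thin set of primes with a bound for traces of products of Kloosterman matrices.

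\section{\bf Introduction}

Let $F$ be $\mathbb Q(i)$ or $\mathbb Q$, with degree $d$, ring of integers $\cO$ and completion $F_\infty$. Put $\N z=|z|^d$. The characters of $F_\infty^\times$ are
$$\omega(z)=\omega_{m,t}(z)=(z/|z|)^m(\N z)^{-it},$$
with $m\in\mathbb Z$ if $d=2$ and $m\in\{0,1\}$ if $d=1$. We write $|\omega|=(1+|m|+|t|)^d$ and $\int d\omega=\sum_m\int dt$. If $\chi$ is a character modulo $q\in\cO$ and $\chi\omega$ is trivial on the units, we have the Hecke $L$-function
$$L(s,\chi\omega)=\sum_{(n)}\chi\omega(n)(\N n)^{-s}.$$
Let $\mathcal N(\sigma;q,T)$ be the total number of zeros $\beta+i\gamma$ of the functions $L(s,\chi\omega_{m,0})$ which have $\beta\ge\sigma$ and $|\omega_{m,\gamma}|\le T$.

The least prime in a residue class is governed by the size of this quantity and by a possible exceptional zero. The latter is the subject of the lower-bound sieve of Friedlander and Iwaniec [FI], from which this work started. Exceptional zeros have since been removed by the zero-free half-planes of [O] and [L1]. The obstacle left by those results is the number of zeros nearer to the critical line.

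The classical bound for this number is
\begin{equation}\label{ingham}
\mathcal N(\sigma;q,T)\ll (T\N q)^{\frac{3(1-\sigma)}{2-\sigma}+\eps}.
\end{equation}
Ingham [I] proved it for $\zeta(s)$ in 1940 and Montgomery [Mo] for Dirichlet characters. The same reasoning gives it over $\mathbb Q(i)$; see [H] and [C] for density theorems in this setting. Large value estimates improve \eqref{ingham} when $\sigma>\frac34$. Over $\mathbb Q$, Guth and Maynard [GM] reached $\sigma>\frac7{10}$, and their method was extended to characters in [CGL]. These methods give nothing for smaller $\sigma$.

We shall prove that, with an absolute constant $c>0$,
\begin{equation}\label{main}
\mathcal N(\sigma;q,T)\ll_\sigma (T\N q)^{\frac{3(1-\sigma)}{2-\sigma}-c(2\sigma-1)^3}
\qquad\text{if }\ \tfrac12<\sigma\le\tfrac34 .
\end{equation}

The exponent in \eqref{ingham} comes from one case only: a smooth character sum whose length $M$ has $M^3$ somewhat larger than $T\N q$. The mean value theorem bounds its sixth moment by $M^{6+\eps}$. We need to save a power here, however small the excess of $M^3$ over $T\N q$ may be on the logarithmic scale. This is Theorem 1, and \eqref{main} is Theorem 2.

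As in [ALM] and [DLY], the sixth moment is turned into a mean square of sums of Kloosterman sums. Like Munshi [Mu], we use the circle method with moduli that factor. Many such moduli then act on a common vector, through an operator which has very few large eigenvalues. A failure of our estimate would force it to have many. Playing a trace against a multiplicity in this way goes back to Sarnak and Xue [SX].

\smallskip
{\bf Remarks.} A proof of the Riemann Hypothesis for Dirichlet $L$-functions has recently been announced, as have proofs for the Dedekind zeta functions of totally real and CM fields; see [L2]. If this stands, it supersedes our two theorems for $F=\mathbb Q$. We keep that case because it costs nothing. We know of no such claim for the characters of infinite order of $\mathbb Q(i)$, and that is the case of interest. Nothing below uses [O], [L1] or [L2]. Our constant $c$ is very small, and we obtain no new value of Linnik's constant.

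\section{\bf Mean Values and a Summation Formula}

Put $\psi(z)=\exp(2\pi i\,{\rm Re}\,z)$, so that $\cO$ is self-dual. Let $\|z\|=\min_{k\in\cO}\N(z-k)$ and
$$\hat f(\theta)=\sum_{k\in\cO}f(k)\psi(k\theta),\qquad
S(a,b;c)=\sums_{u\,({\rm mod}\,c)}\psi\Bigl(\frac{a\bar u+bu}c\Bigr).$$
A star restricts a sum to reduced classes or to primitive characters. Divisors are counted up to units. The number $\eps>0$ is arbitrarily small and may change from line to line.

We use three standard estimates; see [H] and Chapters 5, 7 and 9 of [IK]. Let $f$ be supported on $\N k\ll K$. If $\|\theta_i-\theta_j\|\gg1/\Delta$ for $i\ne j$, then
\begin{equation}\label{ls}
\sum_j|\hat f(\theta_j)|^2\ll(K+\Delta)\|f\|_2^2 .
\end{equation}
For $T\ge1$ we have
\begin{equation}\label{mv}
\sum_{u\,({\rm mod}\,c)}\int_{|\omega|\le T}\Bigl|\sum_{k\ne0}f(k)\psi(uk/c)\omega(k)\Bigr|^2d\omega\ll(T\N c+K)\|f\|_2^2 .
\end{equation}
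(After smoothing, only the pairs $k\equiv k'$ with $|k/k'-1|\ll T^{-1/d}$ contribute.) By Gauss sums, \eqref{mv} also holds with the primitive characters modulo $c$ in place of the additive ones. With the approximate functional equation it gives
\begin{equation}\label{fourth}
\sums_{\chi\,({\rm mod}\,q)}\int_{|\omega|\le T}|L(\tfrac12,\chi\omega)|^4d\omega\ll(T\N q)^{1+\eps}.
\end{equation}

Next we compare additive and multiplicative frequencies. Call $\omega$ and $\beta\in F_\infty$ \emph{separated} if one of the numbers $|\omega|$ and $1+x\N\beta$ is at least $x^\eps$ times the other.

\begin{lem}\label{fm}
Let $\mu$ be a complex measure on $x\le\N y\le8x$ of total variation at most $x^2$. Let $\Omega$ and $\mathcal B$ be sets on which $|\omega|\le x^2$ and $\N\beta\le x^2$ respectively. Put
$$J_1=\int_\Omega\Bigl|\int\omega\,d\mu\Bigr|^2d\omega,\qquad
J_2=x\int_{\mathcal B}\Bigl|\int\psi(\beta y)\,d\mu(y)\Bigr|^2d\beta .$$
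If each $\omega\in\Omega$ is separated from each $\beta\notin\mathcal B$, then $J_1\ll J_2+1$. If each $\beta\in\mathcal B$ is separated from each $\omega\notin\Omega$, then $J_2\ll J_1+1$.
\end{lem}

\begin{proof}
Let $V$ be a smooth cutoff to $\N y\asymp x$, equal to $1$ on the support of $\mu$. By partial integration, $\int V(y)\omega(y)\psi(\beta y)dy$ decays faster than any power of the ratio of $|\omega|$ and $1+x\N\beta$, whichever is the larger. In the first case we may therefore replace $d\mu$ by $V(y)g(y)dy$, where the Fourier transform of $g$ is that of $\mu$ restricted to $\mathcal B$. Now apply Plancherel's theorem on $F_\infty^\times$ and then on $F_\infty$. In the second case exchange the two groups.
\end{proof}

Fix a smooth function $w$ supported in $[1,2]$. Put $x=M^3$ and
$$a(n)=\sum_{n_1n_2n_3=n}\ \prod_{i=1}^3w(\N n_i/M).$$
Let $(A,c)=1$ and $\N c\le x$. For a smooth function $\phi$ put $E(y)=\phi(y_1y_2y_3)\prod w(\N y_i/M)$. Poisson's formula in three variables gives
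$$\sum_na(n)\psi(An/c)\phi(n)=(\N c)^{-3}\sum_{\mathbf k\in\cO^3}\mathcal C(\mathbf k)\hat E(\mathbf k/c),$$
where $\mathcal C(\mathbf k)=\sum_{\mathbf n\,({\rm mod}\,c)}\psi((An_1n_2n_3+\mathbf k\cdot\mathbf n)/c)$. Summing over $n_3$ and sorting by $\ell_1=(n_1,c)$, we find
$$\mathcal C(\mathbf k)=\N c\sum_{\ell_1\mid(c,k_2,k_3)}\N\ell_1\,S(k_1,-\bar Ak_2k_3/\ell_1^2;c/\ell_1).$$
Since $\mathcal C$ is symmetric, this contains Selberg's identity
$$S(a,b;c)=\sum_{\ell_2\mid(a,b,c)}\N\ell_2\,S(1,ab/\ell_2^2;c/\ell_2).$$
Inserting the identity, we get
\begin{multline}\label{vor}
\sum_na(n)\psi(An/c)\phi(n)\\
=\int\phi\,d\mu_c+(\N c)^{-2}\sum_{\ell\mid c}\N\ell\sum_{k\ne0}f_\ell(k)S(1,-\bar Ak;c/\ell).
\end{multline}
Here $f_\ell(k)$ is the sum of $\hat E(\mathbf k/c)$ over the factorizations $\ell=\ell_1\ell_2$ and $k\ell^2=k_1k_2k_3$ with $\ell_1\mid(k_2,k_3)$ and $\ell_2\mid(k_1,k_2k_3/\ell_1^2)$.

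The measure $\mu_c$ accounts for the terms with $k_1k_2k_3=0$. By inclusion and exclusion it is a signed sum of seven measures. In each of them some of the $n_i$ become continuous variables, and $\psi(An_1n_2n_3/c)$ is averaged over their classes. This average is the probability that $c$ divides a product of two of the variables. Hence $\mu_c$ does not depend on $A$, and its total variation is $O(x^{1+\eps}/\N c)$. Partial integration in a continuous variable gives, for every $j\ge0$,
\begin{equation}\label{zero}
m_c(\beta):=\int\psi(\beta y)\,d\mu_c(y)\ll x^{1+\eps}(\N c)^{-1}(1+x\N\beta)^{-j}.
\end{equation}

Finally we note that
\begin{equation}\label{Tdef}
\mathcal Tf(A,c):=\sum_kf(k)S(1,-\bar Ak;c)=\sums_{u\,({\rm mod}\,c)}\psi(-\overline{Au}/c)\hat f(u/c),
\end{equation}
and therefore
\begin{equation}\label{pars}
\sums_{A\,({\rm mod}\,c)}|\mathcal Tf(A,c)|^2\le\N c\sums_{u\,({\rm mod}\,c)}|\hat f(u/c)|^2 .
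\end{equation}

\section{\bf Traces of Kloosterman Matrices}

For $\kappa,\lambda$ modulo $c_0$, let $U(\kappa,\lambda)$ be the matrix indexed by $j,j'$ modulo $c_0$ with entries
$$(\N c_0)^{-1}S\bigl(\lambda,\overline{j+\kappa}-\overline{j'+\kappa};c_0\bigr).$$
The entry is zero if either inverse fails to exist. Up to relabelling, this is a submatrix of a convolution operator whose multiplier is bounded by $1$. So its operator norm is at most $1$.

First let $c_0$ be a prime of odd norm $p$. Let $\nu\ge2$, let $\kappa_1,\dots,\kappa_\nu$ be distinct and let $\lambda_1,\dots,\lambda_\nu$ be non-zero modulo $c_0$. We claim that
\begin{equation}\label{trace}
\tr U(\kappa_1,\lambda_1)\cdots U(\kappa_\nu,\lambda_\nu)\ll_\nu1 .
\end{equation}

We pass to the action of $PGL_2$ on the projective line; compare [Pa]. Define the unipotent maps $g_i(t)$ by
$$\frac1{g_i(t)y+\kappa_i}=\frac1{y+\kappa_i}+t .$$
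The operator $p^{-1}\sum_tS(\lambda_i,t;c_0)g_i(t)$ on $\mathbb P^1$ has norm at most $1$. Deleting its row and column at $\infty$ gives $U(\kappa_i,\lambda_i)$. Hence, up to $O(\nu)$, the trace equals
\begin{equation}\label{sumX}
p^{-\nu}\sum_{(\mathbf y,\mathbf t)\in\cX(\mathbb F_p)}\ \prod_iS(\lambda_i,t_i;c_0).
\end{equation}
Here $\cX\subset(\mathbb P^1)^\nu\times\mathbb A^\nu$ is defined by $y_{i-1}=g_i(t_i)y_i$, the indices being taken modulo $\nu$.

Let $\cK_i$ be the Kloosterman sheaf on $\mathbb A^1$ with trace function $-S(\lambda_i,t;c_0)$. It has weights at most $1$. It is lisse on $\mathbb G_m$, unipotent at $0$ and totally wild at $\infty$ ([K1], Theorem 4.1.1). Let $\cF=\bigotimes t_i^*\cK_i$ on $\cX$. Up to a shift, its compactly supported cohomology is that of an exponential sum on $\cX\times\mathbb G_m^\nu$. So by [K2] its Betti numbers are $O_\nu(1)$. By Deligne's theorem [D], the eigenvalues of Frobenius on $H^j_c$ are at most $p^{(\nu+j)/2}$ in modulus. Thus \eqref{trace} follows once we show, over the algebraic closure, that
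\begin{equation}\label{vanish}
H_c^j(\cX,\cF)=0\qquad\text{for }j>\nu .
\end{equation}

The projection $\pi:\cX\to\mathbb A^\nu$ is proper. Its fibres are finite, except over the set $g_1(t_1)\cdots g_\nu(t_\nu)=1$, where they are projective lines. That set has dimension at most $\nu-2$, because $g_1(t_1)g_2(t_2)$ determines $t_1$ and $t_2$. Artin's vanishing theorem, applied to $\pi_*\cF$ and $R^2\pi_*\cF$, gives $H^j(\cX,\cF)=0$ for $j>\nu$.

It remains to show that $H^j_c=H^j$. With $z=y_i+\kappa_i$ and $z'=y_{i-1}+\kappa_i$, the $i$th equation reads $z-z'=t_izz'$. It defines a surface $\mathcal Y_i\subset(\mathbb P^1)^3$, and these equations define $\overline\cX\subset(\mathbb P^1)^{2\nu}$. Let $\iota:\cX\to\overline\cX$ be the inclusion. We show that $R\iota_*\cF$ vanishes at each point $P$ at which some $\tau_i=1/t_i$ is zero.

There are two local models in which the direct image of $t_i^*\cK_i$ across $\tau_i=0$ has zero stalk.
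\begin{itemize}
\item[(a)] The $\tau_i$-line at the origin. This holds because $\cK_i$ is totally wild.
\item[(b)] The surface $\mathcal Y_i$ at $z=z'=\tau_i=0$. Its equation is $(\tau_i+z)(\tau_i-z')=\tau_i^2$. The nearby cycles of the constant sheaf are those of a node, and inertia acts trivially on their stalks (SGA 7, XV). Their tensor product with $\cK_i$ has no invariants under wild inertia.
\end{itemize}

View the $y_i$ as vertices of a cycle. Call the $i$th edge \emph{open} if $y_{i-1}\ne y_i$ at $P$, and \emph{closed} otherwise. On an open edge, $t_i$ is locally a regular $\mathbb P^1$-valued function of the two endpoints, and $t_i\neq0$. If moreover $t_i=\infty$, then one endpoint $y$ equals $-\kappa_i$, and $\tau_i$ is a unit times $y+\kappa_i$. On a closed edge we have $t_i=0$, unless both endpoints equal $-\kappa_i$.

Suppose that some edge is open. The closed edges join the vertices into paths, and near $P$ the variety $\overline\cX$ is the product of the varieties belonging to these paths. Open edges with $t_i\ne\infty$ contribute lisse factors to $\cF$, which we may ignore.

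Consider an open edge with $t_i=\infty$, and the path containing its endpoint $y=-\kappa_i$. Since the $\kappa$'s are distinct, all edges $j$ of this path have $t_j=0$, and no other open edge selects the same path. The variety of this path is smooth, with coordinates $y$ and the $t_j$. Replace $y$ by $\tau_i$, for all such edges at once. This is an \'etale change of coordinates, after which (a) splits off as an exterior factor. If there is no such edge, some closed edge has $t_i=\infty$. The other edges $j$ of its path then have $t_j=0$, and the variety of the path is locally $\mathcal Y_i$ times the space of these $t_j$. So (b) splits off. In both cases the stalk vanishes by the K\"unneth formula.

Suppose now that all edges are closed. We may assume that $t_1=\infty$. Then every $y_j=-\kappa_1$ and $t_2=\dots=t_\nu=0$. Being unipotent, $\cK_j$ is built near $0$, by exact sequences, from the constant sheaves on the line and on the origin. So it suffices to treat $t_1^*\cK_1$ on each closed subscheme $\{t_j=0,\ j\in J\}$, where $J\subset\{2,\dots,\nu\}$. If some $t_j$ remains free, this subscheme is smooth over $\mathcal Y_1$. Indeed $y_1=g_2(t_2)\cdots g_\nu(t_\nu)y_0$ has $\partial y_1/\partial t_j=-(\kappa_j-\kappa_1)^2\ne0$. So (b) applies. If no $t_j$ is free, then $z=z'$ and $z^2=0$, so (a) applies. This proves \eqref{vanish} and \eqref{trace}.

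For composite $c_0$, the matrix $U$ is a tensor product over prime powers, with $\lambda$ multiplied by a unit in each factor. Let $P(c_0)$ be the norm of the powerful part of $c_0$. We use \eqref{trace}, or Weil's bound, at the good primes and estimate trivially at the others. We obtain

\begin{lem}\label{tracelem}
Let $\N c_0\ll x$. Suppose that $\Delta\ne0$ is divisible by each prime of $c_0$ which divides some $\lambda_i$ or some $\kappa_i-\kappa_j$ with $i\ne j$. Then
$$\tr U(\kappa_1,\lambda_1)\cdots U(\kappa_\nu,\lambda_\nu)\ll_\nu x^\eps P(c_0)\N(c_0,\Delta).$$
The entries of $U(\kappa,\lambda)$ are $\ll x^\eps\bigl(P(c_0)\N(c_0,\lambda)/\N c_0\bigr)^{1/2}$.
\end{lem}

If $0<\N\Delta\le x^{O(1)}$, the divisor bound shows that $\N(c_0,\Delta)$ and $(P(c_0)\N(c_0,\Delta))^{1/2}$ both have mean value $O(x^\eps)$ over any range $\N c_0\asymp C_0\le x$.

\section{\bf A Large Sieve for Kloosterman Sums}

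Fix $0<\delta\le1$. From now on implied constants may depend on $\delta$, and $x$ is large. Put
\begin{equation}\label{param}
W=x^{\delta/10^5},\qquad L=W^{100},\qquad R=W^{210},\qquad\nu=2\lceil10^5/\delta\rceil .
\end{equation}
Fix a prime $s$ with $W<\N s\le2W$. Let $\cP$ be the set of primes $r$ with $R<\N r\le2R$, taken up to units. Suppose that $0<\N q\le x$ and
\begin{equation}\label{ranges}
W^{3000}\le C_0\le x,\qquad C_0\le K\le C_0R^2/W,\qquad C=C_0RW .
\end{equation}
Let $|f|\le1$, with $f$ supported on $\N k\le K$. We consider
\begin{equation}\label{Sigma}
\Sigma=\sum_{\substack{\N c_0\asymp C_0\\ s\nmid c_0}}\ \sum_{r\in\cP}\ \sums_{\substack{A\,({\rm mod}\,c)\\ \|qA/c_0\|\le W^{-2}}}|\mathcal Tf(A,c)|^2,\qquad c=c_0rs .
\end{equation}
Without the restriction on $A$ the natural bound is $C_0RC^2K$. We want to gain a power of $W$.

There are $O(C_0)$ pairs with $r\mid c_0$. By \eqref{pars} and \eqref{ls} they contribute $\ll C_0C(C+K)K\ll C_0RC^2K/W$. From now on $r\nmid c_0$.

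The restriction on $A$ is majorized by $2\Phi(qA/c_0)$, where $\Phi(z)$ is the squared modulus of the mean of $\psi(hz)$ over $\N h\le W$. We have $\Phi(z)=\sum_h\varphi_h\psi(hz)$, with $\varphi_h=\varphi_{-h}\ge0$, $\sum\varphi_h=1$ and $\varphi_0\ll1/W$.

In \eqref{Tdef} put $B=-\bar A$. We drop the condition $(B,rs)=1$ and apply orthogonality modulo $rs$. This fixes the class $b$ of $u$ modulo $rs$. Write $u=b+rsj$ and $\kappa=b/rs$. Then $u/c=(j+\kappa)/c_0$, and $u\equiv rs(j+\kappa)$ when $\kappa$ is read modulo $c_0$. Summing over $B$ modulo $c_0$, we find that the sum over $A$ is at most $2\N c\sum_b\langle H_\kappa G_\kappa,G_\kappa\rangle$, where
$$G_\kappa(j)=\hat f\Bigl(\frac{j+\kappa}{c_0}\Bigr),\qquad H_\kappa=\sum_h\varphi_hU\bigl(\kappa,qh\,\overline{rs}^{\,2}\bigr).$$
Since $0\le\Phi\le1$, we have $0\le H_\kappa\le1$. So we may admit all $b$ prime to $r$. Let $H'_\kappa$ be the part of $H_\kappa$ with $h\ne0$. It is Hermitian, of norm at most $1$.

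For fixed $c_0$, let $\kappa$ run modulo $\cO$ over these fractions, for all $r$. By \eqref{ls},
\begin{equation}\label{triv}
\sum_\kappa\|G_\kappa\|_2^2\ll C_0R^2W\|f\|_2^2\ll\Xi,\qquad\text{where }\ \Xi=C_0R^2WK .
\end{equation}
We shall prove that, on average over $c_0$,
\begin{equation}\label{goal}
\sum_\kappa\langle H_\kappa G_\kappa,G_\kappa\rangle\ll x^\eps\,\Xi\,W^{-1/\nu}.
\end{equation}

\smallskip
{\bf Removing the large Fourier coefficients.} Put $Z=W^{220}$. We work on the box $|{\rm Re}\,k|,|{\rm Im}\,k|\le K^{1/d}$, one class $v$ modulo $s$ at a time. Start from the restriction of $f$ to this class. As long as the current function has a Fourier coefficient larger than $K/Z$, subtract its orthogonal projection on the corresponding character, restricted to the class and the box. Each step lowers the squared norm by $\gg K/Z^2$. We end with $f=f^\sharp+\sum_vf_v$, where $f_v$ is supported on the class $v$ and
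\begin{equation}\label{unif}
\|f_v\|_2^2\ll K/W,\qquad|\hat f_v|\le K/Z .
\end{equation}
On the box, $f^\sharp$ is a combination of characters whose coefficients have absolute sum $O(WZ^2)$. Also $\|f^\sharp\|_2^2\ll K$. By positivity we may treat the two parts of $f$ separately.

For $f^\sharp$, the term $h=0$ contributes $O(\Xi/W)$ by \eqref{triv}. Summing geometric series, we have $\|G_\kappa\|_1\ll x^\eps WZ^2K$. So Lemma \ref{tracelem} gives, on average over $c_0$,
$$\langle H'_\kappa G_\kappa,G_\kappa\rangle\ll x^\eps C_0^{-1/2}W^2Z^4K^2\ll C_0K/W .$$
There are $O(R^2W)$ fractions $\kappa$, so \eqref{goal} holds for $f^\sharp$. We may now assume that $f=\sum_vf_v$.

\smallskip
{\bf Collecting nearby fractions.} Let $\mathcal D$ be a fundamental square (or interval) for $s^{-1}\cO$. Write our fractions as $\kappa+e/s$, with $\kappa\in\mathcal D$ and $e$ running modulo $s$. Cut $\mathcal D$ into equal cells $I$ of measure $\asymp R^{-2}$. Distinct fractions satisfy $\N(\kappa-\kappa')\gg R^{-2}W^{-1}$, so each cell contains $O(W)$ of them.

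For $\kappa\in I$ we replace $G_{\kappa+e/s}$ by $G_{\xi+e/s}$ and average over all points $\xi\in I$. For a fixed $\eta=\xi-\kappa$, the difference of the two vectors belongs to the sequence $f(k)(\psi(k\eta/c_0)-1)$. By \eqref{ranges} this sequence has squared norm $O(K/W)$. So by \eqref{triv} the replacement costs a factor $2$ and an error $O(\Xi/W)$.

The substitution $j\to j-e\bar s$ turns $H_{\kappa+e/s}$ into $H_\kappa$. It turns $G_{\xi+e/s}(j)$ into $\hat f((j+\xi)/c_0+e\bar c_0/s)$. Summing over $e$ by orthogonality, we are left with
\begin{equation}\label{left}
\N s\sum_I\frac1{|I|}\int_I\ \sum_{v\,({\rm mod}\,s)}\langle H_IG_{\xi,v},G_{\xi,v}\rangle\,d\xi .
\end{equation}
Here $H_I=\sum_{\kappa\in I}H_\kappa$, and $G_{\xi,v}$ is the vector belonging to $f_v$. The point is that the one operator $H_I$ now acts on $\N s$ vectors.

\smallskip
{\bf The vectors are nearly orthogonal.} Their Gram matrix $\Gamma$ has entries
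$$\Gamma_{v,v'}=\N c_0\sum_{l\in\cO}\psi(l\xi)\sum_kf_v(k+c_0l)\overline{f_{v'}(k)} .$$
Only one class of $l$ modulo $s$ occurs, so the characters $\psi(l\xi)$ are orthogonal on $\mathcal D$. The term $l=0$ occurs only for $v=v'$. For $l\ne0$ we average over $c_0$ and use the divisor bound. By \eqref{unif}, the mean of $\sum_{v,v'}|\Gamma_{v,v'}|^2$ over $\xi\in\mathcal D$ and $c_0$ is
\begin{equation}\label{gram}
\begin{aligned}
&\ll C_0^2\sum_v\|f_v\|_2^4+x^\eps C_0\sum_{v,v'}\int|\hat f_v\hat f_{v'}|^2\\
&\ll C_0^2K^2/W+x^\eps C_0WK^3/Z^2\ll C_0^2K^2/W .
\end{aligned}
\end{equation}

\smallskip
{\bf The operator has few large eigenvalues.} Let $H=\sum_{\kappa\in I}H'_\kappa$, and let $\|H\|_{(\nu)}=(\tr H^\nu)^{1/\nu}$ be its Schatten norm. Let $\mathcal E$ be the part of the expansion of $\tr H^\nu$ in which $\kappa_1,\dots,\kappa_\nu$ are distinct.

We follow Pisier [Pi]. By M\"obius inversion on set partitions, $\tr H^\nu-\mathcal E$ is a bounded combination of sums in which the $\kappa_i$ are merely required to be constant on the blocks of a partition. Suppose the partition has $j<\nu$ singletons. Then it has at most $(\nu-j)/2$ other blocks. Each singleton sums to $H$, so H\"older's inequality bounds the sum by
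$$\ll\|H\|_{(\nu)}^j\bigl(W^{1/2}C_0^{1/\nu}\bigr)^{\nu-j}.$$
As $C_0^{1/\nu}\le W^{1/2}$, it follows that $\|H\|_{(\nu)}\ll|\mathcal E|^{1/\nu}+W$.

To each term of $\mathcal E$ we apply Lemma \ref{tracelem} with
$$\Delta=q\prod_ih_i\prod_{i<j}r_ir_js(\kappa_i-\kappa_j).$$
This is non-zero and independent of $c_0$. The total weight of the terms is $O(W^\nu)$. Using the mean values noted after the lemma, we get
\begin{equation}\label{schatten}
\|H\|_{(\nu)}^2\ll x^\eps W^2\qquad\text{on average over }c_0 .
\end{equation}

The operator $\sum_vG_{\xi,v}G_{\xi,v}^*$ has the same non-zero eigenvalues as $\Gamma$, and there are at most $2W$ of them. By H\"older's inequality, the sum over $v$ in \eqref{left} is
$$\ll\bigl(W^{1/2}+\|H\|_{(\nu)}W^{1/2-1/\nu}\bigr)\|\Gamma\|_{(2)} .$$
The first term comes from $h=0$. By \eqref{gram}, \eqref{schatten} and Cauchy's inequality, this has mean value $O(x^\eps W^{1-1/\nu}C_0K)$. There are $O(R^2/W)$ cells, so \eqref{goal} follows. We have proved

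\begin{prop}\label{kls}
Under the conditions \eqref{ranges}, the sum \eqref{Sigma} satisfies
$$\Sigma\ll x^\eps C^3KW^{-1-1/\nu}.$$
\end{prop}

\section{\bf Sifting by a Thin Set of Primes}

To apply Proposition \ref{kls}, we must approximate nearly every point by fractions whose denominators are divisible by $s$ and by a prime of $\cP$. Given coprime $c_1,c_2$ with $\N c_2\le\N c_1\le\sqrt x$, let $\mathcal L$ be the set of coprime pairs $(u,v)$, up to units, with
\begin{equation}\label{uv}
|v|\le L^{1/d},\qquad2L^{1/d}\le|u|\le3L^{1/d},\qquad s\,\|\,uc_1+vc_2 .
\end{equation}
It depends only on the class of $(c_1,c_2)$ modulo $s^2$, which we fix. Counting lattice points, we see that it has $\Lambda\asymp L^2/W=W^{199}$ elements. Since $L^2$ is much smaller than $R$, no two of them are proportional modulo a prime $r\in\cP$.

We need the lower tail of the number of $r$ dividing some $uc_1+vc_2$. Over $\mathbb Q$ it could be taken from Young's large sieve for rationals [Y]. Two applications of Poisson's formula, in the spirit of his recursion, give enough in both fields.

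For $\mathbf c=(c_1,c_2)\in\cO^2$, put $g_r(\mathbf c)=0$ if $r\mid\mathbf c$. Otherwise put
$$g_r(\mathbf c)=\#\{(u,v)\in\mathcal L:\ r\mid uc_1+vc_2\}-\frac\Lambda{\N r+1}.$$
This is a function of mean zero on the projective line modulo $r$, and $|g_r|\le1$. Its Fourier transform modulo $r$ at $\mathbf h$ is $\N r\,g_r(\mathbf h^\perp)$, where $\mathbf h^\perp=(h_2,-h_1)$.

Call $\mathbf c$ degenerate if some $uc_1+vc_2$ vanishes. For $1\le X\le x$, the box $\N c_1,\N c_2\le X$ contains $O(\Lambda X)$ degenerate points. At the other points of the box, $\sum_r|g_r(\mathbf c)|\ll\Lambda$. For coefficients $|b_r|\le1$ put $V(\mathbf c)=\sum_rb_rg_r(\mathbf c)$. Let $\mathcal M_j(X)$ be the maximum, over all such coefficients, of $\sum|V(\mathbf c)|^j$ taken over the non-degenerate points of the box.

Let $j$ be even and bounded. Let $V_j$ be the part of $V^j$ with distinct primes, and put $D=\sum_r|g_r|^2$. Newton's identities give $|V_j|\ll|V|^j+D^{j/2}$. For real $b_r$ they also give $V^j\le2V_j+O(D^{j/2})$. In bounding $\mathcal M_j(X)$ we may take the $b_r$ real. We sum the last inequality over $\cO^2$ with a Gaussian weight. If $m=r_1\cdots r_j$ and $g_m=\prod g_{r_i}$, then Poisson's formula reads
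$$\sum_{\mathbf c}g_m(\mathbf c)e^{-\pi|\mathbf c|^2X^{-2/d}}=\frac{X^2}{\N m}\sum_{\mathbf h\ne0}g_m(\mathbf h^\perp)e^{-\pi|\mathbf h|^2(X/\N m)^{2/d}}.$$
The terms outside the box of size $X'=x^\eps R^j/X$ are negligible. Inside it we separate $\N m$ by a Mellin integral on the line ${\rm Re}\,z=1/\log x$. This only changes the coefficients $b_r$. Hence
\begin{multline}\label{rec}
\mathcal M_j(X)\ll X^2\Lambda^{j/2}+\Lambda XR^{j/2}\\
+x^\eps X^2R^{-j}\bigl(\mathcal M_j(X')+X'^2\Lambda^{j/2}+\Lambda X'R^j\bigr),
\end{multline}
and the second line is absent if $X'<1$.

Take $X=\sqrt x$. Choose even numbers $j$ and $j'$ with $x^{3/4}R^{-2}\le R^j\le x^{3/4}$ and $X'R^{-3}\le R^{j'}\le X'/R$. Applied to $j'$ and $X'$, the inequality \eqref{rec} has no second line. It gives
$$\mathcal M_j(X')\ll\Lambda^{j-j'}\mathcal M_{j'}(X')\ll X'^2\Lambda^{j-j'/2}.$$
We insert this in \eqref{rec}. Since $\Lambda\asymp R^{199/210}$ and $R\le x^{0.0021}$, we get
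$$\Lambda^{-j}\mathcal M_j(X)\ll x^\eps\bigl(x\Lambda^{-j/2}+R^j\Lambda^{-j'/2}+\Lambda X(R/\Lambda)^j\bigr)\ll x^{0.648}.$$
Now take $b_r=1$ and note that $\sum_r\Lambda/(\N r+1)\asymp\Lambda/\log x$. The pairs we started from are non-degenerate, by \eqref{uv}. Summing over the $O(W^4)$ classes modulo $s^2$, we obtain

\begin{lem}\label{cover}
For all but $O(x^{0.65})$ coprime pairs with $\N c_2\le\N c_1\le\sqrt x$, there are $\gg L^2/(W\log x)$ primes $r\in\cP$ which divide $uc_1+vc_2$ for some coprime $u,v$ satisfying \eqref{uv}.
\end{lem}

All that matters about the exponent $0.65$ is that it is less than $\frac23$.

\section{\bf The Sixth Moment}

Let $T\ge1$ and $T\N q\le x^{1-\delta}$. Let $\Omega$ be the set of $\omega$ with $|\omega|\le T$ and $|\omega|\N q\ge x^{1/6}$. We estimate
\begin{equation}\label{sixth}
\mathcal S=\sums_{\chi\,({\rm mod}\,q)}\int_\Omega\Bigl|\sum_nw(\N n/M)\chi\omega(n)\Bigr|^6d\omega .
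\end{equation}
The cube of the inner sum has coefficients $a(n)$. By Gauss sums and Lemma \ref{fm},
\begin{equation}\label{toB}
\mathcal S\ll x\int_\fB|\hat a(\alpha)|^2d\alpha+x .
\end{equation}
Here $\fB\subset F_\infty/\cO$ consists of the points $b/q+\beta$ with
$$(b,q)=1,\qquad x^{1/7}/\N q\le1+x\N\beta\le x^\eps T .$$
In particular, $\|q\alpha\|\le x^{\eps-\delta}$ on $\fB$.

Put $Q=\sqrt x$ and $Y=W^{1/B_0\nu}$, where $B_0$ is a large absolute constant. The sign $\lesssim$ will hide a factor $Y^{O(1)}$ whose exponent is absolute and independent of $B_0$. For each $\alpha$, Dirichlet's theorem gives coprime $a_1,c_1$ with $0<\N c_1\le Q$ and $\N(c_1\alpha-a_1)\ll1/Q$.

\smallskip
{\bf Small denominators.} Suppose that $c=c_1$ has $\N c\le Q/Y$. We claim that
\begin{equation}\label{major}
\sums_{A\,({\rm mod}\,c)}\int_{\N\beta\ll1/Q\N c}|\hat a(A/c+\beta)-m_c(\beta)|^2d\beta\ll x^\eps Q .
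\end{equation}
By Lemma \ref{fm}, it suffices to take $\phi=\omega$ in \eqref{vor} and to bound the mean square of the last term, over $A$ and $|\omega|\le x^\eps Q/\N c$, by $x^{1+\eps}Q$.

We may truncate to $\N k_i\le x^\eps Q/M$, so that $\N k\le x^\eps Q$. Write $w(z)=\int\tilde w(u)z^{-1/2-iu}du$. By the local functional equation, the Fourier transform of $w(\N y/M)\omega(y)$ at $\xi\ne0$ is
$$\bar\omega(\xi)(M/\N\xi)^{1/2}\int\tilde w(u)\gamma(\omega,u)(M\N\xi)^{iu}du,\qquad|\gamma(\omega,u)|=1 .$$
Take the three integrals outside. Apart from a factor of modulus $1$ independent of $k$, the coefficient $f_\ell(k)$ becomes $\bar\omega(k)$ times a sequence independent of $\omega$. This sequence has squared norm $O(x^{1+\eps}(\N c)^3/(\N\ell)^2)$. By \eqref{pars} and \eqref{mv}, each $\ell$ contributes
$$\ll(\N c)^{-4}(\N\ell)^3\cdot\frac{\N c}{\N\ell}\cdot Q\cdot\frac{x^{1+\eps}(\N c)^3}{(\N\ell)^2}=x^{1+\eps}Q .$$
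This proves \eqref{major}. The sum over $c$ is $O(x^{1+\eps}/Y)$.

Next we bound the contribution of $m_c(\beta)$ on $\fB$. By \eqref{zero} we may assume that $x\N\beta\le x^\eps$, and then $\|qA/c\|\ll x^{\eps-\delta}$. If $c\nmid q$, this quantity is non-zero, so there are $O(x^{\eps-\delta}\N c)$ classes $A$. These terms give $O(x^{1+\eps-\delta})$ in all. If $c\mid q$, then $A/c$ is the centre $b/q$ itself. The lower bound in the definition of $\fB$ then gives $O(x^{6/7+\eps})$.

\smallskip
{\bf Exceptional pairs.} Now let $\N c_1>Q/Y$. Choose $a_2,c_2$ with $a_1c_2-a_2c_1=1$ and $\N c_2\le\N c_1$. Summing over $n_3$ first, we have
$$\hat a(\alpha)\ll x^\eps\sum_{\N n\le4M^2}M(1+M\|n\alpha\|)^{-2}\ll x^{2/3+\eps}.$$
For the last step, split $n$ into boxes whose side is a small multiple of $|c_1|$. In each box the points $n\alpha$ are $\gg1/|c_1|$ apart modulo $\cO$, and $M\le\N c_1\le M^2$.

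The pair $(c_1,c_2)$ determines $a_1$ modulo $c_1$. So the $\alpha$ whose pair is exceptional in Lemma \ref{cover} form a set of measure $O(Yx^{-0.35})$. They contribute $O(x^{0.99})$.

\smallskip
{\bf The remaining points.} For $u,v,r$ as in Lemma \ref{cover}, put $A=ua_1+va_2$ and $c=uc_1+vc_2$. Then $(A,c)=1$ and $A/c-a_1/c_1=-v/cc_1$. Hence
$$LQ/Y\ll\N c\ll LQ,\qquad\N(\alpha-A/c)\ll Y^2/x,\qquad\|qA/c\|\lesssim x^{-\delta}.$$
So, for some $C$ in this range, the remaining points contribute
\begin{equation}\label{rest}
\lesssim\frac W{L^2x}\max_{\N\beta\ll Y^2/x}\ \sum_{r\in\cP}\ \sum_{\substack{\N c\asymp C\\ r\mid c,\ s\|c}}\ \sums_{\substack{A\,({\rm mod}\,c)\\ \|qA/c\|\le x^{-\delta/2}}}|\hat a(A/c+\beta)|^2 .
\end{equation}
Each $c$ occurs for $O(1)$ primes $r$. Apply \eqref{vor} with $\phi(y)=\psi(\beta y)$. By \eqref{zero}, the term $m_c(\beta)$ contributes $\lesssim x/L^2$.

In the other terms we may truncate to $\N k_i\le Y^3C/M$. Thus $\N(k\ell^2)\le K$, where $K=Y^9C^3/x$. As a function of $c/C^{1/d}$, the quantity $x^{-1}\hat E(\mathbf k/c)$ and its first three derivatives are $\lesssim1$. So Fourier inversion in this variable lets us assume that $f_\ell=xf_\ell^*$, where $f^*_\ell\lesssim1$ is independent of $c$. By Cauchy's inequality over the divisors $\ell$, these terms contribute
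\begin{equation}\label{ells}
\lesssim\frac{Wx}{L^2C^4}\sum_\ell\Sigma_\ell,\qquad\Sigma_\ell=(\N\ell)^2\sum_{r}\sum_{c\equiv0\,(\ell)}\sums_A|\mathcal Tf^*_\ell(A,c/\ell)|^2,
\end{equation}
with $r,c,A$ as in \eqref{rest}. Each class modulo $c/\ell$ occurs at most $\N\ell$ times.

If $\N\ell\le W^{1/2}$, then $c/\ell=c_0rs$ and $\|qA/c_0\|\le\N(\ell rs)x^{-\delta/2}\le W^{-2}$. The conditions \eqref{ranges} hold with $C_0=C/(RW\N\ell)$ and with $K/(\N\ell)^2$ in place of $K$. Indeed, the ratio of these two numbers is at least $1$ and is $\lesssim L^2RW=R^2W^{-9}$. Proposition \ref{kls} gives
$$\Sigma_\ell\lesssim C^3KW^{-1-1/\nu}(\N\ell)^{-2}.$$
If $\N\ell>W^{1/2}$, we use \eqref{pars} and \eqref{ls}. The moduli $c/\ell$ are divisible by $s/(s,\ell)$, so we can take $\Delta=C^2\N(s,\ell)/W(\N\ell)^2$. This gives
$$\Sigma_\ell\lesssim C^3KW^{-1}\N(s,\ell)(\N\ell)^{-2},$$
and the sum over these $\ell$ is $\lesssim C^3KW^{-3/2}$.

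Therefore \eqref{ells} is $\lesssim C^2L^{-2}W^{-1/\nu}\ll xW^{-1/\nu}$. If $B_0$ is large enough, it is $O(x/Y)$. Altogether, the integral in \eqref{toB} is $O(x^{1+\eps}/Y)$. Recalling \eqref{param}, we arrive at

\begin{theorem}
There is an absolute constant $c'>0$ with the following property. Let $w$ be smooth and supported in $[1,2]$, let $0<\delta\le1$ and let $x=M^3$. If $T\ge1$ and $T\N q\le x^{1-\delta}$, then the sixth moment \eqref{sixth} satisfies
$$\mathcal S\ll_{w,\delta}x^{2-c'\delta^2}.$$
\end{theorem}

\section{\bf The Zeros}

Put $C=T\N q$ and $\theta=2\sigma-1$, so that $0<\theta\le\frac12$. The exponent in \eqref{ingham} is
$$e_0=3u_0(1-\theta)=1-2u_0\theta,\qquad\text{where }\ u_0=1/(3-\theta).$$
At the cost of a factor $C^\eps$, we may count only the primitive characters to one divisor of $q$, which we again call $q$. A unit interval of ordinates holds $O(\log C)$ zeros of each function. So we may discard the $O(C^{1/2+\eps})$ zeros with $|\omega_{m,\gamma}|\N q\le C^{1/2}$, because $e_0\ge\frac35$.

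We detect the other zeros in the usual way, with a short mollifier. Let $\omega=\omega_{m,\gamma}$. Let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. By the functional equation,
$$0=L(\beta,\chi\omega)=\sum_{(n)}\chi\omega(n)(\N n)^{-\beta}V(\N n/C^2)+O(C^{-10}).$$
Multiply by $\sum_{\N l\le C^\eps}\mu(l)\chi\omega(l)(\N l)^{-\beta}$. The product has coefficients
$$b(n)=\sum_{l\mid n,\ \N l\le C^\eps}\mu(l)V(\N(n/l)/C^2).$$
Here $b(1)=1$, and $b(n)=0$ for $1<\N n\le C^\eps$.

Take a smooth partition of unity, and remove $(\N n)^{-\beta}$ by a Mellin integral with a rapidly decreasing kernel. For one of $O(\log C)$ lengths $C^u$, with $\eps\ll u\ll1$, the polynomial
$$D(\chi\omega)=\sum_{(n)}b(n)w(\N n/C^u)\chi\omega(n)$$
then satisfies, for every fixed $j\ge1$,
$$\int_{|t-\gamma|\le C^\eps}|D(\chi\omega_{m,t})|^jdt\gg_j(C^{u\sigma}/\log C)^j .$$
Let $C^e$ be the number of zeros belonging to this length. We sum the last inequality over them, and from here on omit terms $O(\eps)$ from the exponents. Put
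$$u_1=1/(3-\theta/2),\qquad\eta=c'(\theta/7)^2,$$
where we may assume that $c'\le1$.

Suppose first that $u\le u_1$. Choose an integer $k$ with $\frac94u_1\le ku\le3u_1$, and apply \eqref{mv} to $D^k$. This gives
$$e\le\max\bigl(ku(1-\theta),\,1-ku\theta\bigr)\le e_0-\theta/72,$$
because $u_0-u_1\ge\theta/18$ and $\frac94u_1-2u_0\ge\frac1{72}$.

If $u>u_1$, we take the sum over $l$ outside by the triangle inequality. What remains is a smooth character sum of length $M=C^u/\N l$. For $u\ge u_0+\eta/4$, we express it by $L$-values on the critical line and use \eqref{fourth}. This gives
$$e\le1-2u\theta\le e_0-\theta\eta/2 .$$

Finally, suppose that $u_1<u<u_0+\eta/4$. Then $V=1$ on the support of the sum. Since $1-1/3u_1=\theta/6$, Theorem 1 applies with $\delta=\theta/7$. The characters that occur lie in $\Omega$, because we discarded the small conductors. Hence
$$e\le3u(1-\theta)-\eta\le e_0-\eta/4 .$$

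In all three cases we have saved $\gg\theta^3$. This proves

\begin{theorem}
There is an absolute constant $c>0$ with the following property. Let $F=\mathbb Q(i)$ or $\mathbb Q$, and let $\frac12<\sigma\le\frac34$. Then for every non-zero $q\in\cO$ and every $T\ge2$,
$$\mathcal N(\sigma;q,T)\ll_\sigma(T\N q)^{\frac{3(1-\sigma)}{2-\sigma}-c(2\sigma-1)^3}.$$
\end{theorem}

\end{document}
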